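\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate,url}
\numberwithin{equation}{section}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lemma}[thrm]{Lemma}
\newtheorem{prop}[thrm]{Proposition}
\newtheorem{rmrk}[thrm]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathbb P}
\newcommand{\T}{\mathbb T}
\newcommand{\OO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\newcommand{\ve}{\varepsilon}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\bz}{\mathbf z}
\newcommand{\by}{\mathbf y}

\begin{document}

\begin{abstract}
We construct compact simply connected supersymmetric solutions of the heterotic equations of motion in dimension six with non-zero flux, positive $\alpha'$ and arbitrarily many generations. For each $m\ge0$ we give a simply connected non-K\"ahler threefold with trivial canonical bundle and Euler characteristic $288(3m+1)$, together with a stable bundle of rank four which has the Chern classes of the tangent bundle. On these we solve the Killing spinor equations and the anomaly cancellation, with curvature term taken from an SU(3)-instanton on the tangent bundle. The torsion connection has holonomy SU(3). The threefolds are crepant resolutions of quotients of Calabi--Gray manifolds by the binary tetrahedral group.
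\end{abstract}

\title[Heterotic compactifications with arbitrarily many generations]{Simply connected non-K\"ahler heterotic compactifications\\ with arbitrarily many generations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\setcounter{tocdepth}{2}\tableofcontents

\section{Introduction. Field equations and the number of generations}

At low energy, a compactification of the heterotic string to four dimensions is described by a compact six-manifold $X$ with a metric $g$, a three-form flux $H$, a dilaton $\phi$, and a unitary connection $A$ with curvature $F^A$ on a bundle $V$. Put $\nabla^\pm=\nabla^g\pm\frac12H$. The background is supersymmetric when a non-zero spinor $\epsilon$ satisfies \cite{Str}
\begin{equation}\label{sup}
\nabla^+\epsilon=0,\qquad (d\phi-\tfrac12H)\cdot\epsilon=0,\qquad F^A\cdot\epsilon=0 .
\end{equation}
The flux is tied to the gauge field by the anomaly cancellation condition
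\begin{equation}\label{ac}
dH=\frac{\alpha'}4\Big(Tr(R\wedge R)-Tr(F^A\wedge F^A)\Big),\qquad \alpha'>0 .
\end{equation}
Here $R$ is the curvature of a metric connection $\nabla$ on $TX$ and $Tr(R\wedge R)=\sum_{a,b}R_{ab}\wedge R_{ab}$ in an orthonormal frame. The same trace is used on the real bundle underlying $V$. Together, \eqref{sup} and \eqref{ac} form the Hull--Strominger system. The equations of motion are
\begin{gather}\nonumber
Ric^g_{ij}-\frac14H_{imn}H_j{}^{mn}+2\nabla^g_i\nabla^g_j\phi-\frac{\alpha'}4\Big[F^A_{imab}F^A_j{}^{mab}-R_{imab}R_j{}^{mab}\Big]=0,\\ \label{mot}
\nabla^g_i(e^{-2\phi}H^i{}_{jk})=0,\qquad \nabla^+_i(e^{-2\phi}(F^A)^i{}_j)=0 .
\end{gather}
They follow from \eqref{sup} and \eqref{ac} when $\nabla$ is an SU(3)-instanton \cite[Theorem 1.1]{FIUV}, and only in that case \cite{Iv}.

If $A$ has structure group $\mathrm{SU}(4)\subset E_8$, the four-dimensional theory has $\frac12|c_3(V)|$ net generations of chiral fermions (see \cite{CHSW,BBDGS}). For the standard embedding on a K\"ahler Calabi--Yau threefold the number of generations is $\frac12|\chi(X)|$. It is expected to be bounded, since these threefolds are expected to form finitely many families. We ask whether any such bound survives once flux is allowed.

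Compact solutions of \eqref{sup}--\eqref{mot} with non-zero flux were first found by Fern\'andez, Ivanov, Ugarte and Villacampa \cite{FIUV}, on a nilmanifold. Further homogeneous ones appear in \cite{FeiYau,OUV}. On K\"ahler threefolds there are solutions close to the Ricci-flat metric \cite{AGF,CPY}, following the method of \cite{LY2}. Garcia-Fernandez \cite{GF} solved \eqref{sup}--\eqref{mot} on torus bundles over K3 surfaces. On these bundles Fu and Yau \cite{FY} had solved \eqref{sup} and \eqref{ac} with the Chern connection, and their result was extended to orbifold bases in \cite{FGV}. The non-K\"ahler manifolds in this list all have Euler characteristic zero. The vanishing of the number of generations on the torus bundles is discussed in \cite{BTY}, where quotients with $\chi\ne0$ are proposed.

The work closest to ours is that of Fei, Huang and Picard \cite{FHP}. They solved \eqref{sup} and \eqref{ac} on infinitely many topological types, the generalized Calabi--Gray manifolds. These are not simply connected, the curvature term is that of the Chern connection rather than of an instanton, and the gauge bundles have $c_3=0$. Simply connected non-K\"ahler threefolds with trivial canonical bundle and unbounded $b_2$ were constructed in \cite{HS}, without the heterotic equations. Giusti and Spotti \cite{GS} solved the first two equations of \eqref{sup} on crepant resolutions of non-K\"ahler orbifolds, but not \eqref{ac}.

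We show that the number of generations is unbounded, even for simply connected solutions of the equations of motion with full holonomy and a stable gauge bundle. In Section \ref{proof} we prove

\begin{thrm}\label{main}
For every integer $m\ge0$ there are a compact simply connected complex threefold $X_m$, with holomorphically trivial canonical bundle and no K\"ahler metric, and a holomorphic bundle $V_m$ of rank four with trivial determinant, such that
$$c_2(V_m)=c_2(X_m),\qquad c_3(V_m)=\chi(X_m)=288(3m+1).$$
For every $\alpha'>0$ the pair $(X_m,V_m)$ carries a smooth solution of the Killing spinor equations \eqref{sup} and the anomaly cancellation \eqref{ac} with the following properties.
\begin{enumerate}
\item[a)] The metric connection $\nabla$ on $TX_m$ is an {\rm SU(3)}-instanton, so the equations of motion \eqref{mot} hold.
\item[b)] The flux is non-zero and the holonomy group of $\nabla^+$ is {\rm SU(3)}.
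\item[c)] The bundle $V_m$ is stable and the holonomy group of $A$ is {\rm SU(4)}.
\end{enumerate}
In particular, the net number of generations is $144(3m+1)$.
\end{thrm}

The instanton $\nabla$ will be abelian, with curvature of order $\alpha'^{-1/2}$. As $\alpha'\to0$ the gauge bundle drops out, leaving a reduced system for a metric and three closed $(1,1)$-forms. On a twistor family of four-tori over a curve this system becomes linear, apart from a positivity condition (Section \ref{pre}). It has an explicit solution with constant dilaton (Section \ref{CG}). That solution does not descend to the simply connected orbifolds which we construct in Section \ref{fam}. However, one of these orbifolds degenerates to a family on which it is defined, and this gives positivity (Section \ref{pos}). Branched covers then produce infinitely many orbifold solutions. We resolve their singularities in Section \ref{glue} and add the gauge bundle in Section \ref{inst}.

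\begin{rmrk}
As in \cite{Iv,GF}, the instanton $\nabla$ is one of the unknowns. Ours preserves $g$ but not the complex structure. It is not $\nabla^-$, which cannot be an instanton on a compact solution with $H\ne0$ \cite{FIUV}; see \cite{MP} for the role of $\nabla^-$ in the $\alpha'$-expansion. Theorem \ref{main} concerns the equations \eqref{sup}--\eqref{mot}, taken as exact. We do not treat higher corrections or the quantization of the flux.
\end{rmrk}

\section{The supersymmetry equations with an abelian tangent instanton}

\subsection{The conditions in $d=6$}
Let $(X,J)$ be a compact complex threefold with a nowhere vanishing holomorphic $(3,0)$-form $\Omega$, and let $d^c=i(\bar\partial-\partial)$. For a Hermitian metric $g$ put
$$\omega=g(J\cdot,\cdot),\qquad |\Omega|^2_\omega\,\omega^3=i\,\Omega\wedge\bar\Omega,\qquad \Psi_\omega=|\Omega|_\omega\,\omega^2 .$$
Suppose that the real bundle $TX$ is isomorphic to a sum of three Hermitian holomorphic line bundles with first Chern forms $\Theta_1,\Theta_2,\Theta_3$. By polar decomposition the isomorphism can be made an isometry onto $(TX,g)$. The three Chern connections then define a metric connection $\nabla$ with $Tr(R\wedge R)=8\pi^2\sum\Theta_j^2$. Let $A$ be the Chern connection of a Hermitian holomorphic bundle $(V,h)$, and set $H=-d^c\omega$ and $e^{-2\phi}=|\Omega|_\omega$. By \cite{Str,LY2} and \cite[Theorem 1.1]{FIUV}, the equations \eqref{sup}--\eqref{mot} hold under the following conditions.
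\begin{enumerate}
\item[a)] Gravitino and dilatino equations: $d\Psi_\omega=0$.
\item[b)] Gaugino equation: $F_h\wedge\omega^2=0$.
\item[c)] Instanton condition on $\nabla$: $\Theta_j\wedge\omega^2=0$ for $j=1,2,3$.
\item[d)] Anomaly cancellation:
\begin{equation}\label{ac6}
dd^c\omega=-2\pi^2\alpha'\Big(\sum_j\Theta_j\wedge\Theta_j-2\,ch_2(V,h)\Big).
\end{equation}
\end{enumerate}
Rescaling $g$ rescales $\alpha'$, so it suffices to solve these for one positive value of $\alpha'$.

\subsection{The reduced system}
We shall take $2\pi^2\alpha'=\delta^2$ and $\Theta_j=\delta^{-1}\gamma_j+O(1)$. The limit $\delta\to0$ of a), c), d) is the \emph{reduced system}
\begin{equation}\label{red}
d\Psi_\omega=0,\qquad \gamma_j\wedge\Psi_\omega=0,\qquad dd^c\omega=-\sum_{j=1}^3\gamma_j\wedge\gamma_j
\end{equation}
for a Hermitian form $\omega$ and closed real $(1,1)$-forms $\gamma_1,\gamma_2,\gamma_3$.

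\section{Preliminaries on twistor families of tori}\label{pre}

Let $1,e_1,e_2,e_3$ be the standard basis of $\HH$ and put $i=e_1$. We identify $\HH$ with $\C^2$ by letting complex scalars act from the right. Left multiplications are then complex linear, and the unit quaternions form SU(2). The map $[s]\mapsto-sis^{-1}$ identifies $\PP^1$ with the unit sphere $S^2\subset\mathrm{Im}\,\HH$. Let $\Gamma\subset\HH$ be the ring of Hurwitz quaternions and $\T^4=\HH/\Gamma$.

Let $\Sigma$ be a Riemann surface with local coordinate $z=x+iy$, and write $\Delta=\partial_x^2+\partial_y^2$. Let $n:\Sigma\to S^2$ be holomorphic, so that locally $n=-sis^{-1}$ with $s$ holomorphic. On $\Sigma\times\HH$ let $J$ be the complex structure of $\Sigma$ on the first factor and left multiplication by $n$ on the second. Since $\overline{nq}\,s=\bar qs\,i$, the map
\begin{equation}\label{chart}
(z,q)\mapsto(z,\zeta),\qquad \zeta=\bar q\,s(z)\in\C^2,
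\end{equation}
is a holomorphic chart. Thus $\Sigma\times\HH$ is the total space of $\cN\oplus\cN$, where $\cN=n^*\OO(1)$.

A map $a:\Sigma\to\HH$ is a holomorphic section exactly when $a_y=na_x$, or equivalently when $\bar as$ is holomorphic. Constants are holomorphic sections, so $J$ descends to $M=\Sigma\times\T^4$. The map $n$ is also one, since $\bar ns=si$. As holomorphic maps to $S^2$ are harmonic, we have
\begin{equation}\label{neq}
n_y=n\,n_x,\qquad \Delta n=-2|n_x|^2n .
\end{equation}

For $v\in\mathrm{Im}\,\HH$ define two-forms on $\HH$ by $\sigma^+_v(q,q')=\langle vq,q'\rangle$ and $\sigma^-_v(q,q')=\langle qv,q'\rangle$. Given $u:\Sigma\to\R$ and $w:\Sigma\to\mathrm{Im}\,\HH$, the form
$$\sigma=u\,\sigma^+_n+\sigma^-_w$$
has type $(1,1)$ and satisfies $\sigma^2=2(u^2-|w|^2)\vol$, where $\vol$ is the volume form of $\HH$. It is positive on the fibres when $u>|w|$.

For an $\HH$-valued one-form $\eta=\eta_xdx+\eta_ydy$ on $\Sigma$ put
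$$\gamma_\eta=dx\wedge\langle\eta_x,dq\rangle+dy\wedge\langle\eta_y,dq\rangle .$$
This is a closed $(1,1)$-form exactly when $d\eta=0$ and $\eta_y=n\eta_x$. We then call $\eta$ \emph{admissible}. Right multiples of an admissible form by constant quaternions are admissible.

\begin{lemma}\label{form}
For $\sigma$ as above and $\eta$ admissible,
\begin{align*}
dd^c\sigma&=dx\wedge dy\wedge\big((\Delta u+2|n_x|^2u)\,\sigma^+_n+\sigma^-_{\Delta w}\big),\\
-\gamma_\eta\wedge\gamma_\eta&=dx\wedge dy\wedge\big(|\eta_x|^2\sigma^+_n+\sigma^-_{\bar\eta_x\eta_y}\big).
\end{align*}
\end{lemma}

\begin{proof}
We have $d^c\sigma=dy\wedge J\sigma_x-dx\wedge J\sigma_y$. Here $J$ fixes $\sigma^+_n$ and every $\sigma^-_v$, and changes the sign of $\sigma^+_v$ for $v\perp n$. So the $\sigma^-$ part of $dd^c\sigma$ has coefficient $\Delta w$, and the $\sigma^+$ part has coefficient
$$(u_xn-un_x)_x+(u_yn-un_y)_y=(\Delta u)n-u\Delta n .$$
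Now use \eqref{neq}. The second formula follows from
$$2\langle e,dq\rangle\wedge\langle ne,dq\rangle=|e|^2\sigma_n^++\sigma^-_{\bar ene},\qquad e\in\HH .$$
This is immediate for $e=1$, $n=e_1$, and the general case follows by left and right multiplications.
\end{proof}

For $w=0$ the first formula is in \cite{FHP}.

Suppose now that $\cN^2\cong K_\Sigma$. We may then regard $s$ as a pair of sections of $K_\Sigma^{1/2}$. If we use the frame $\sqrt{dz}$ in \eqref{chart}, the form
\begin{equation}\label{Om}
\Omega=dz\wedge d\zeta^1\wedge d\zeta^2
\end{equation}
does not depend on the coordinate. It is a holomorphic volume form on $M$, invariant under translations. Write $i\Omega\wedge\bar\Omega=\hat\omega\wedge\vol$, with $\hat\omega$ an area form on $\Sigma$.

\begin{prop}\label{lin}
Let $\eta$ be admissible and suppose that
\begin{equation}\label{uw}
\Delta u+2|n_x|^2u=3|\eta_x|^2,\qquad \Delta w=-\bar\eta_x\eta_y,\qquad u>|w| .
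\end{equation}
Then for every $\lambda>0$ the reduced system \eqref{red} on $M$ is solved by
\begin{equation}\label{ans}
\omega=\omega_\Sigma+\sigma,\qquad \omega_\Sigma=\lambda^2(u^2-|w|^2)\,\hat\omega,\qquad \gamma_j=\gamma_{\eta e_j} .
\end{equation}
Moreover $|\Omega|_\omega(u^2-|w|^2)$ is constant.
\end{prop}

\begin{proof}
The last claim follows from $\omega^3=6\lambda^2(u^2-|w|^2)^2\,\hat\omega\wedge\vol$. Hence $\Psi_\omega$ is the sum of a constant multiple of $\vol$ and of $2|\Omega|_\omega\,\omega_\Sigma\wedge\sigma$. Both terms are closed, and both have zero product with $\gamma_j$ by degree. The third equation follows from Lemma \ref{form}, because $\sum_j\bar e_jve_j=-v$ for imaginary $v$.
\end{proof}

The conditions \eqref{uw} make sense without the assumption on $K_\Sigma$. They are preserved by pull-back along holomorphic maps of curves.

\section{The Calabi--Gray manifolds revisited}\label{CG}

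By \eqref{neq} the form $dn$ is admissible and $-\bar n_xn_y=|n_x|^2n$. So for every holomorphic $n$ the conditions \eqref{uw} have the solution
\begin{equation}\label{model}
\eta=dn,\qquad u=\tfrac32,\qquad w=-\tfrac12n .
\end{equation}

Let $\Sigma$ be compact, $n$ non-constant and $\cN^2\cong K_\Sigma$. Then $M$ is a Calabi--Gray manifold \cite{Cal1}; these exist in every genus at least three (see \cite{FHP}). The bundle $TM$ is trivial. The forms $\gamma_j$ given by \eqref{model} are exact, so all their real multiples are Chern forms of topologically trivial line bundles. Given $\alpha'>0$ and $c>0$, put $\Theta_j=\big((2\pi^2\alpha')^{-1}+2c^2\big)^{1/2}\gamma_j$, and let $V$ be the sum of six line bundles with Chern forms $\pm c\gamma_j$. Then \eqref{ac6} is the last equation of \eqref{red}. Since $u^2-|w|^2=2$, Proposition \ref{lin} gives

\begin{prop}
On every Calabi--Gray manifold $\Sigma\times\T^4$ and for every $\alpha'>0$, the metric $\omega=2\lambda^2\hat\omega+\frac32\sigma^+_n-\frac12\sigma_n^-$ with the above connections solves \eqref{sup}--\eqref{mot}, with non-zero flux, non-flat gauge field and constant dilaton.
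\end{prop}

These solutions have no net generations. We use \eqref{model} as a model in Section \ref{pos}.

\section{A family of simply connected threefolds}\label{fam}

\subsection{Tetrahedral spinors}
Let $G\subset\mathrm{SU}(2)$ be the group of units of $\Gamma$, the binary tetrahedral group. It acts on $\T^4$ by left multiplication. Let $B\subset\PP^1$ be a set of $b>0$ points. By a \emph{tetrahedral spinor} with branch set $B$ we mean a multivalued nowhere vanishing holomorphic section $s$ of $K^{1/2}_{\PP^1}\otimes\C^2=\OO(-1)\otimes\C^2$ over $\PP^1\setminus B$ such that:
\begin{enumerate}
\item[(i)] analytic continuation multiplies $s$ on the left by elements of $G$;
\item[(ii)] if $z=t^3$ is a coordinate centred at a point of $B$, then $ts$ extends to a holomorphic function of $t$ which is non-zero at $t=0$;
\item[(iii)] $[s]$ is not constant.
\end{enumerate}

The germs $gs$, $g\in G$, form a principal $G$-cover of $\PP^1\setminus B$. Let $\Sigma$ be its compactification; we do not need it to be connected. By (ii), $\Sigma\to\PP^1$ has ramification index three over $B$, with local coordinate $t$. The map $n=[s]$ is holomorphic on $\Sigma$ and equivariant. Since $\sqrt{dz}=\sqrt3\,t\sqrt{dt}$, the spinor $s$ becomes a nowhere vanishing section of $K_\Sigma^{1/2}\otimes\C^2$. So Section \ref{pre} applies to $M=\Sigma\times\T^4$. The diagonal action of $G$ preserves $\bar qs$, hence $J$ and $\Omega$. Put $Z=M/G$.

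Non-trivial stabilizers occur only over $B$. An element $g$ of order three has $|g-1|^4=9$ fixed points $q_0$ on $\T^4$. At the corresponding points of $M$ we have the holomorphic coordinates
\begin{equation}\label{fix}
\big(t,\ \overline{(q-q_0)}\,(ts)\big).
\end{equation}
In these $\Omega$ has constant coefficient and $g$ acts as a scalar cube root of unity. Thus $Z$ has $9b$ singular points of type $\C^3/\Z_3$. Blowing them up replaces each by a plane $\PP^2$ with normal bundle $\OO(-3)$. We obtain a smooth threefold $X$ on which $\Omega$ extends without zeros, with a fibration $\pi:X\to\PP^1$.

\begin{prop}\label{top}
$X$ is simply connected, admits no K\"ahler metric, and has $\chi(X)=24b$.
\end{prop}

\begin{proof}
Let $\Pi$ be the orbifold fundamental group of $\PP^1$ with cone points of order three at $B$. It acts on the universal cover $\tilde\Sigma$ of a component of $\Sigma$, and $Z=(\tilde\Sigma\times\HH)/(\Gamma\rtimes\Pi)$. The group $\Gamma\rtimes\Pi$ is generated by the elements whose second component is elliptic. Each of them has a fixed point, since $g-1$ is invertible on $\HH$ when $g$ has order three. So $Z$ is simply connected by \cite{Arm}, and so is $X$ by van Kampen's theorem.

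A K\"ahler form on $X$ would induce a class $[\sigma_v^++\sigma_w^-]\in H^2(\T^4,\R)$ on the smooth fibres, locally constant over the base. It has type $(1,1)$ only if $v$ is parallel to $n$. By (iii) this forces $v=0$, and then the class does not have positive square.

The smooth fibres have Euler characteristic zero. A fibre over $B$ contributes $(0-9)/3+9\cdot3=24$.
\end{proof}

\begin{lemma}\label{MW}
The map $a\mapsto\bar as$ identifies the sheaf on $\PP^1$ of equivariant holomorphic sections with $\OO(-1)\otimes\C^2$. Consequently there is no non-zero equivariant holomorphic section on $\Sigma$, and each class in $H^1(\Sigma,\HH)^G$ contains exactly one equivariant admissible form.
\end{lemma}

\begin{proof}
If $a$ is equivariant and holomorphic, then $\psi=\bar as$ is single valued. It is $O(|z|^{-1/3})$ at the points of $B$, hence holomorphic there. Conversely, if $\psi$ is holomorphic, then $\bar a=(t\psi)(ts)^{-1}$ is smooth in $t$.

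Now $\OO(-1)$ has no cohomology, and taking $G$-invariants is exact. So the Dolbeault operator of $\cN\oplus\cN$ is an isomorphism from equivariant sections to equivariant $(0,1)$-forms. It sends $a$ to the complex antilinear part of $da$. Hence for each closed equivariant $\eta$ there is a unique equivariant $a$ such that $\eta+da$ is admissible.
\end{proof}

\subsection{Spinors with twelve branch points}\label{twelve}
We use Klein's tetrahedral forms \cite{Kl} in $\bz=(z_1,z_2)$:
$$P=z_1^4+2\sqrt{-3}\,z_1^2z_2^2+z_2^4,\qquad Q=z_1^4-2\sqrt{-3}\,z_1^2z_2^2+z_2^4,$$
and the multiple $T$ of $z_1z_2(z_1^4-z_2^4)$ with $P^3-Q^3=T^2$. There is a cubic character $\kappa$ of $G$, with kernel the quaternion group $Q_8$, such that
$$P\circ g=\kappa(g)P,\qquad Q\circ g=\kappa(g)^{-1}Q,\qquad T\circ g=T .$$
The map $(P,Q,T)$ is the quotient of $\C^2$ by $Q_8$, and it is unramified away from the origin. Hence $(Q,T):\C^2\to\C^2$ has degree $24$ and is ramified only along $P=0$. It is the quotient by the group $\{\kappa(g)g\}$ of order $24$. The Hessian of $Q$ is a non-zero multiple of $P$. Put
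$$S=P^{-1}(\partial_2Q,-\partial_1Q).$$
This map is homogeneous of degree $-1$, vanishes nowhere, and satisfies
\begin{equation}\label{Seq}
S(\kappa(g)g\bz)=gS(\bz),\qquad S(g\bz)=\kappa(g)\,gS(\bz).
\end{equation}
So $n_0=[S]:\PP^1\to S^2$ is an equivariant map of degree three. Its critical points are the four zeros $o_1,\dots,o_4$ of $P$, and they are simple. Each $o_k$ is fixed by some $g\in G$ of order three. Hence $n_k=n_0(o_k)$ lies on the axis of $g$, and
\begin{equation}\label{rat}
\sqrt3\,n_k=\pm(2g+1)\in\Gamma .
\end{equation}

For small $\tau\in\C$ define a multivalued map $\by(\bz)$, homogeneous of degree one, and a section $s_\tau$ by
\begin{equation}\label{stau}
Q(\by)=(1+\tau)^{1/3}Q(\bz),\qquad T(\by)=T(\bz),\qquad s_\tau(\bz)=S(\by(\bz)).
\end{equation}
Then $P(\by)^3=P(\bz)^3+\tau Q(\bz)^3$. For $\tau\ne0$ the right side has twelve simple zeros, which form the set $B$.

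Fix a small $c>0$. Let $U_k\ni o_k$ be the four discs where $|P/Q|<c$, and let $U_\infty=\{|P/Q|>c/2\}$. On any compact set missing the $o_k$, and for $\tau$ small, there is a single-valued \emph{principal branch} with $\by$ close to $\bz$. On it $s_\tau\to S$ as $\tau\to0$. It satisfies $\by(g\bz)=g\by(\bz)$, so that
\begin{equation}\label{sym}
s_\tau(g\bz)=\kappa(g)\,g\,s_\tau(\bz),\qquad g\in G .
\end{equation}

On $U_k$ normalize $\bz$ by $Q(\bz)=1$ and use $P=P(\bz)$ as a coordinate. The functions $(P,Q)$ are local coordinates on $\C^2$ near a non-zero point where $P$ vanishes. So the continuation of the principal branch to $U_k$ has the form
\begin{equation}\label{cap}
s_\tau=\rho^{-1}\,Y_k(\rho,\tau),\qquad \rho=(P^3+\tau)^{1/3},
\end{equation}
where $Y_k$ is a fixed nowhere vanishing holomorphic map, defined near $(0,0)$. By \eqref{Seq} and \eqref{cap}, $s_\tau$ is a tetrahedral spinor with $b=12$ for all small $\tau\neq0$.

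\subsection{Branched covers}\label{covers}
For $m\ge1$ consider the three-cycles $(2l-1,2l,2l+1)$, $1\le l\le2m$, on $d=4m+1$ letters. Let $\pi_1$ be the product of those with $l$ odd and $\pi_2$ the product of those with $l$ even. Each is a product of $m$ disjoint cycles, and together they act transitively. By Riemann's existence theorem there is a connected cover $f$ of degree $d$ with monodromies $\pi_1,\pi_1^{-1},\pi_2,\pi_2^{-1}$ over four points of $B$. It has $4m$ triple points and no other ramification, so its source is $\PP^1$ by the Riemann--Hurwitz formula. For $m=0$ let $f$ be the identity.

The derivative $f'$ has only double zeros, so it has a single-valued square root. By (ii), $(s_\tau\circ f)\sqrt{f'}$ is regular and non-zero at the triple points. It is therefore a tetrahedral spinor, branched at the remaining points of $f^{-1}(B)$. Their number is
\begin{equation}\label{b}
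b=12(4m+1)-3\cdot4m=12(3m+1).
\end{equation}
We write $\Sigma_m$, $Z_m$, $X_m$ for the associated curve, orbifold and threefold. The map $f$ lifts to an equivariant holomorphic map $\Sigma_m\to\Sigma_0$ compatible with $n$. By Proposition \ref{top}, $\chi(X_m)=288(3m+1)$. The parameter $\tau$ is fixed in the next section.

\section{Solutions of the reduced system on the orbifolds}\label{pos}

We need a solution of \eqref{uw} on $\Sigma_0$ with $u,w$ invariant and $\eta$ equivariant, that is $g^*\eta=g\eta$. The form $dn$ transforms by conjugation, so \eqref{model} does not qualify. We construct an equivariant $\eta$ which tends to $dn_0$ as $\tau\to0$.

In this section \emph{symmetric} means invariant under the linear action of $G$ on the base $\PP^1$. This action should not be confused with the deck action on $\Sigma_0$. The next lemma uses the quadratic differential of a Jacobi field, as in \cite{MR}.

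\begin{lemma}\label{jac}
Let $\mu=|(n_0)_x|^2$. The only symmetric solution of $\Delta u+2\mu u=0$ on $\PP^1$ is $u=0$.
\end{lemma}

\begin{proof}
Away from the $o_k$ the metric $\mu|dz|^2$ has curvature one. So $(\log\mu)_{z\bar z}=-\mu/2$, while $u_{z\bar z}=-\mu u/2$. It follows that the quadratic differential
$$\big(u_{zz}-(\log\mu)_zu_z\big)dz^2$$
is holomorphic there, with at most simple poles at the $o_k$. It is symmetric, and $dz^2/z$ is not invariant under the rotation of order three about $o_k$. So it has no poles, and it vanishes.

The Hessian of $u$ is therefore $-u\mu|dz|^2$. This says that the vector $v=un_0+dn_0(\mathrm{grad}\,u)$ is constant, and $u=\langle v,n_0\rangle$. By symmetry $v$ is fixed by all rotations of the tetrahedron, so $v=0$.
\end{proof}

\begin{prop}\label{exist}
For small $\tau\ne0$ the conditions \eqref{uw} have a smooth solution on $\Sigma_0$ in which $u,w$ are invariant, and $\eta$ is equivariant with periods in $\frac1{\sqrt3}\Gamma$.
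\end{prop}

\begin{proof}
\emph{Step 1: the form $\eta$.} Since $\OO(-1)$ has no cohomology, there are unique holomorphic sections $\psi_\infty$ on $U_\infty$ and $\psi_k$ on $U_k$ of $\OO(-1)\otimes\C^2$ with
\begin{equation}\label{cousin}
\psi_\infty-\psi_k=\bar n_k\,s_\tau\quad\text{on }U_\infty\cap U_k,
\end{equation}
where $s_\tau$ is the principal branch. They are given by Cauchy integrals, so they depend continuously on $\tau$, also at $\tau=0$. For $\tau=0$ they are
$$\psi_\infty=\bar n_0S=S\,i,\qquad \psi_k=\overline{(n_0-n_k)}\,S .$$
Indeed, $S$ has a simple pole at $o_k$, so the last expression is bounded there.

For $\tau\ne0$ let $a_\infty,a_k$ be the equivariant holomorphic sections which correspond to $\psi_\infty,\psi_k$ by Lemma \ref{MW}. On the principal sheet over $U_\infty\cap U_k$ we have $a_\infty-a_k=n_k$. On the other sheets the difference lies in $Gn_k$. So $\eta=da_\infty=da_k$ is a global equivariant admissible form. Its periods lie in $\frac1{\sqrt3}\Gamma$ by \eqref{rat}.

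\emph{Step 2: convergence.} The two-forms
\begin{equation}\label{dens}
|n_x|^2dx\wedge dy,\qquad |\eta_x|^2dx\wedge dy,\qquad \bar\eta_x\eta_y\,dx\wedge dy=\tfrac12\,\bar\eta\wedge\eta
\end{equation}
are invariant under the deck group, so they descend to $\PP^1$. Away from the $o_k$ they converge pointwise, as $\tau\to0$, to the same forms for $n=n_0$ and $\eta=dn_0$.

On a compact subset of $U_k$, \eqref{cap} gives $n=[Y_k]$ and $\bar a_k=(\rho\psi_k)Y_k^{-1}$. Hence
$$|dn|+|\eta|\le C\big(1+|d\rho/dP|\big)=C\big(1+|P|^2|P^3+\tau|^{-2/3}\big),$$
with $C$ independent of $\tau$. The right side is uniformly bounded where $|P|\ge2|\tau|^{1/3}$. By scaling, the integral of its $p$-th power over $|P|\le2|\tau|^{1/3}$ is $O(|\tau|^{2/3})$ for every $p<3$. So the forms \eqref{dens} are bounded in $L^{4/3}(\PP^1)$. By Vitali's theorem they converge in $L^{5/4}(\PP^1)$. Recall also that $W^{2,5/4}(\PP^1)\subset C^0(\PP^1)$.

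\emph{Step 3: the equation for $w$.} On each piece of the cover, $\bar\eta\wedge\eta$ is the differential of the invariant form $\bar a_\infty\eta$ or $\bar a_k\eta$. By Stokes' theorem, its integral over $\PP^1$ is, up to sign,
$$\sum_k\bar n_k\oint da_\infty .$$
Here the $k$-th integral is over a circle in $U_\infty\cap U_k$, on the principal sheet. That sheet is single valued, so the sum is zero. Hence the equation for $w$ can be solved on $\PP^1$. Choose the solution with the same mean as $-n_0/2$. By Step 2 and \eqref{model}, $w\to-n_0/2$ uniformly.

\emph{Step 4: the equation for $u$.} Let $g\in G$. By \eqref{sym} and the equivariance of $n_0$, the substitution $\psi(\bz)\mapsto\kappa(g)^{-1}g^{-1}\psi(g\bz)$ takes a solution of \eqref{cousin} to a solution. By uniqueness, on the principal sheet,
$$a_\infty(g\bz)=g\,a_\infty(\bz)\,g^{-1},\qquad n(g\bz)=g\,n(\bz)\,g^{-1}.$$
So the first two forms in \eqref{dens} are symmetric on $U_\infty$, and by analyticity on $\PP^1\setminus B$.

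Consider the operators $u\mapsto(\Delta u+2|n_x|^2u)\,dx\wedge dy$, from symmetric $W^{2,5/4}$ functions to symmetric $L^{5/4}$ forms. By Step 2 they converge in norm as $\tau\to0$. The limit is Fredholm of index zero, and it is invertible by Lemma \ref{jac}. So for small $\tau$ the equation for $u$ has a symmetric solution, and $u\to3/2$ uniformly.

It follows that $u>|w|$ for small $\tau$. The lifts of $u$ and $w$ to $\Sigma_0$ are bounded. Away from finitely many points they solve the equations in \eqref{uw}, whose coefficients are smooth on $\Sigma_0$. These singularities are removable, so the lifts are smooth.
\end{proof}

Fix such a $\tau$. Pulling $(\eta,u,w)$ back to $\Sigma_m$ and applying Proposition \ref{lin}, we obtain

\begin{thrm}\label{orb}
For all $m\ge0$ and $\lambda>0$, the formulas \eqref{ans} define a solution of the reduced system \eqref{red} on the orbifold $Z_m$. The classes $\sqrt3\,[\gamma_j]\in H^2(Z_m,\R)$ are rational.
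\end{thrm}

\section{Solutions of the reduced system on the resolutions}\label{glue}

From now on $m$ is fixed and dropped from the notation.

\subsection{The equation}
We deform the metric in a way which preserves the third equation of \eqref{red}, following the use of Aeppli classes in \cite{GRST}. On $Z$ or on $X$, let $\omega_0$ be a Hermitian form and $\gamma_j$ closed real $(1,1)$-forms with $dd^c\omega_0=-\sum\gamma_j^2$. Let $W$ be a finite-dimensional space of closed real $(1,1)$-forms which contains the $\gamma_j$. The unknown $\xi=(\beta,f,\nu)$ consists of a real one-form $\beta$, functions $f=(f_1,f_2,f_3)$, and $\nu\in W$. Put
$$\omega(\xi)=\omega_0+\nu+(d\beta)^{1,1}+\sum_j\big(df_j\wedge d^cf_j-2f_j\gamma_j\big),\qquad \gamma_j(\xi)=\gamma_j+dd^cf_j .$$
Since $dd^c(df_j\wedge d^cf_j)=-(dd^cf_j)^2$, for every $\xi$ we have
\begin{equation}\label{keep}
dd^c\omega(\xi)=-\sum_j\gamma_j(\xi)^2 .
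\end{equation}

Fix a non-zero smooth function $\vartheta\ge0$ on $\PP^1$ supported away from $B$. For a Hermitian form $\omega$, let $\cF(\xi,\omega)$ have the three components
\begin{align*}
\cF_1&=dd^*\beta-|\Omega|_{\omega_0}^{-1}\,d^*{*}\Psi_\omega,\\
\cF_{2,j}&=\vartheta\int\vartheta f_j\,\omega_0^3-\frac{3\,\gamma_j(\xi)\wedge\Psi_\omega}{\omega_0\wedge\Psi_{\omega_0}},\\
\cF_3&=\Big(\nu'\mapsto\int\nu'\wedge\Psi_\omega\Big)\in W^* .
\end{align*}
Here $*$ and $d^*$ refer to $\omega_0$.

\begin{lemma}\label{gauge}
If $\cF(\xi,\omega)=0$, then $d\Psi_\omega=0$, $\gamma_j(\xi)\wedge\Psi_\omega=0$, $d^*\beta=0$ and $\int\vartheta f_j\,\omega_0^3=0$.
\end{lemma}

\begin{proof}
Take the $L^2$ product of $|\Omega|_{\omega_0}\cF_1$ with $dd^*\beta$. This gives $dd^*\beta=0$, hence $d^*\beta=0$ and $d\Psi_\omega=0$. Since $\cF_3=0$, it follows that $\int\gamma_j(\xi)\wedge\Psi_\omega=0$. Now integrate $\cF_{2,j}$ against $\omega_0\wedge\Psi_{\omega_0}$.
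\end{proof}

Write $\cF(\xi)=\cF(\xi,\omega(\xi))$. Its zeros solve \eqref{red}. Let $\cL$ be its derivative at $\xi=0$. A variation $\dot\omega$ of $\omega_0$ gives
\begin{equation}\label{var}
\dot\Psi=|\Omega|_{\omega_0}\big(2\,\omega_0\wedge\dot\omega-\tfrac12(\Lambda\dot\omega)\,\omega_0^2\big),
\end{equation}
where $\Lambda$ is the trace with respect to $\omega_0$. Every real two-form $\theta$ satisfies $*(\omega_0\wedge\theta)=(\Lambda\theta)\omega_0+\theta-2\theta^{1,1}$. So for $\dot\omega=(d\beta)^{1,1}$ we get
$$\dot\Psi=|\Omega|_{\omega_0}(\omega_0\wedge d\beta-*d\beta).$$
Therefore, apart from the terms of finite rank which come from $\nu$, $\vartheta$ and $\cF_3$,
\begin{equation}\label{L}
\cL(\beta,f)=\Box(\beta,f)+C_1\cdot\nabla^g(\beta,f)+C_0\cdot(\beta,f),
\end{equation}
where $\Box$ is the Hodge Laplacian of $\omega_0$. With $K=|d\omega_0|+|d\log|\Omega|_{\omega_0}|+\sum|\gamma_j|$, the coefficients satisfy
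$$|C_1|\le CK,\qquad |C_0|\le C\Big(K^2+\sum|\nabla^g\gamma_j|\Big).$$
In particular $\cL$ is Fredholm of index zero.

\subsection{The linearization on the orbifold}
On $Z$ take for $(\omega_0,\gamma_j)$ the solution of Theorem \ref{orb}, and let $W$ consist of all $\gamma_\eta$ with $\eta$ equivariant and admissible. Then $\cF(0)=0$, because $\nu\wedge\Psi_{\omega_0}=0$ for $\nu\in W$.

\begin{prop}\label{inj}
For $\lambda$ large, $\cL$ is injective on $Z$.
\end{prop}

\begin{proof}
We work with $G$-invariant objects on $M$. Averaging over the translations of $\T^4$ preserves $G$-invariance and commutes with $\cL$. So we may treat separately the kernel elements with mean zero on each fibre and the translation invariant ones.

In the first case $\nu=0$ and the terms of finite rank vanish. The base has size $\lambda$ and the fibres have fixed size. So $C_0$, $C_1$, the curvature of $\omega_0$ and the second fundamental form of the fibres are $O(\lambda^{-1})$. By \eqref{L} and the Bochner formula, $\|\nabla^g\xi\|^2_{L^2}\le C\lambda^{-1}\|\xi\|^2_{L^2}$. The Poincar\'e inequality on the fibres gives $\|\xi\|^2_{L^2}\le C\|\nabla^g\xi\|^2_{L^2}+C\lambda^{-2}\|\xi\|^2_{L^2}$. Hence $\xi=0$ for large $\lambda$.

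Now let $\xi$ be translation invariant. The proof of Lemma \ref{gauge} applies to the linearized equations. It gives $d^*\beta=0$, $\int\vartheta f_j\,\omega_0^3=0$ and
\begin{equation}\label{ker}
d\dot\Psi=0,\qquad \int\nu'\wedge\dot\Psi=0\quad(\nu'\in W),\qquad dd^cf_j\wedge\Psi_{\omega_0}+\gamma_j\wedge\dot\Psi=0 .
\end{equation}
Write $\beta=\beta_\Sigma+\langle a,dq\rangle$, with $\beta_\Sigma$ an invariant form on $\Sigma$ and $a:\Sigma\to\HH$ equivariant. Put $d\beta_\Sigma=k\,\omega_\Sigma$. Then $\dot\omega=k\,\omega_\Sigma+\theta$, where
$$\theta=\nu+(\gamma_{da})^{1,1}-2\sum f_j\gamma_j$$
has degree one along the base and degree one along the fibre. By \eqref{var},
$$\dot\Psi=|\Omega|_{\omega_0}\big(-\tfrac12k\,\sigma^2+2\,\sigma\wedge\theta+k\,\omega_\Sigma\wedge\sigma\big).$$
The form $|\Omega|_{\omega_0}\sigma^2$ is a constant multiple of $\vol$. So the part of $d\dot\Psi=0$ of base degree one says that $dk=0$. As $k\,\omega_\Sigma$ is exact, $k=0$.

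Thus $\dot\Psi=dx\wedge\iota_{v_x}\vol+dy\wedge\iota_{v_y}\vol$ for an equivariant $\HH$-valued one-form $v$. Since $\dot\Psi$ is closed and $J$-invariant, $v$ is admissible. The second equation in \eqref{ker} says that $\int_\Sigma\langle\eta\wedge v\rangle=0$ for all equivariant admissible $\eta$. By Lemma \ref{MW} and Poincar\'e duality, $[v]=0$ in $H^1(\Sigma,\HH)^G$, and then $v=0$. So $\dot\Psi=0$ and $\theta=0$. By the last equation in \eqref{ker} each $f_j$ is constant, hence zero.

Write $\nu=\gamma_\eta$. The closed form $\gamma_{\eta+da}$ now has no $(1,1)$-part. It is therefore the real part of a holomorphic two-form, which is translation invariant and restricts to zero on the fibres. Such a form is the contraction of $\Omega$ with an equivariant holomorphic section, so it vanishes by Lemma \ref{MW}. Thus $da=-\eta$ is admissible, and the same lemma gives $a=0$ and $\nu=0$. Finally $\beta=\beta_\Sigma$ is closed, hence exact because $\Sigma/G=\PP^1$. It is also coclosed, so it vanishes.
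\end{proof}

We fix such a $\lambda$.

\subsection{Resolving the singularities}
We use the usual weighted estimates of the Kummer construction; compare \cite{Joy,BM,GS}. At each singular point, a linear change of \eqref{fix} gives coordinates with radius $r$ in which $\Omega$ has constant coefficient and $\omega_0=\omega_{\C^3}+O(r)$. The local potentials below are taken $\Z_3$-invariant.

Near this point write each $\nu\in W$ as $dd^c\phi_\nu$, with $\phi_\nu=O(r^2)$ linear in $\nu$, and put $\phi_j=\phi_{\gamma_j}$. The form $\omega_0-\omega_{\C^3}-\sum d\phi_j\wedge d^c\phi_j$ is $dd^c$-closed. By the local $\partial\bar\partial$-lemma it equals $(d\beta_0)^{1,1}$ for a real one-form $\beta_0$. Since it vanishes at the origin, we may subtract from $\beta_0$ its Taylor polynomial of degree one and assume $\beta_0=O(r^2)$.

Calabi's Ricci-flat K\"ahler metric on $\OO_{\PP^2}(-3)$ has holonomy SU(3). Off the zero section it is $\omega_{\C^3}+dd^c\varphi$, with $\varphi=O(r^{-4})$ at infinity and corresponding bounds on derivatives \cite{Cal2}, \cite[Section 8.2]{Joy}. Its rescalings have potentials $\varphi_a(\cdot)=a^2\varphi(\cdot/a)$.

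For $p\in B$ let $E_p$ be the sum of the nine exceptional planes over $p$. Take $\ve>0$ small and $t=(t_p)\in\mathcal T=[\frac12,2]^B$. At each singular point over $p$ choose $a$ so that, for the rescaled Calabi metric, $\Psi_\omega$ has integral $\ve^4t_p/9$ over the plane. Then $a$ is a constant multiple of $\ve t_p^{1/4}$.

Put $r_\ve=\ve^{6/7}$. Let $\varsigma$ be a fixed cut-off function of $r/r_\ve$, equal to $0$ for $r\le r_\ve$ and to $1$ for $r\ge2r_\ve$. Near each plane set
\begin{align*}
\nu_\ve&=dd^c(\varsigma\phi_\nu),\\
\omega_\ve&=\omega_{\C^3}+dd^c\big((1-\varsigma)\varphi_a\big)+\big(d(\varsigma\beta_0)\big)^{1,1}+\sum_jd(\varsigma\phi_j)\wedge d^c(\varsigma\phi_j),
\end{align*}
and keep the orbifold forms elsewhere. These are smooth forms on $X$ with $dd^c\omega_\ve=-\sum\gamma_{j,\ve}^2$. For $r\le r_\ve$ the metric is Calabi's and $\nu_\ve=0$. Since $\ve^6r_\ve^{-6}=r_\ve$, on the annuli $r_\ve\le r\le2r_\ve$ we have
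\begin{equation}\label{ann}
|\partial^l(\omega_\ve-\omega_{\C^3})|\le C_lr_\ve^{1-l},\qquad |\partial^l\nu_\ve|\le C_lr_\ve^{-l}|\nu| .
\end{equation}
We define $\cF$ and $\cL$ on $X$ using $\omega_\ve$, $\gamma_{j,\ve}$ and the forms $\nu_\ve$.

Let $\hat r$ be a weight comparable to $\max(r,\ve)$ near the planes and to $1$ elsewhere. Let $C^{l,1/2}_{-k}$ be the weighted H\"older space whose norm bounds $\hat r^{k+j}|(\nabla^g)^j\cdot|$ for $j\le l$, together with the corresponding scaled H\"older seminorm. We regard $\cF$ as a map from a ball in $C^{2,1/2}_{-1}\oplus W$ to $C^{0,1/2}_{-3}\oplus W^*$.

\begin{lemma}\label{unif}
For small $\ve$ the operator $\cL$ on $X$ is invertible, and its inverse is bounded independently of $\ve$ and $t$.
\end{lemma}

\begin{proof}
The index is zero, so it is enough to exclude a sequence with $\ve\to0$, $\|\xi\|=1$ and $\|\cL\xi\|\to0$. A subsequence converges, away from the singular points, to a solution of the linearized equations on $Z$. The integral conditions pass to the limit because $|\dot\Psi|\le C\hat r^{-2}$ and $\nu'_\ve$ is bounded. The limit is $O(r^{-1})$, with gradient $O(r^{-2})$. In real dimension six it is therefore a weak solution across the singular points, and so it is smooth on the orbifold. By Proposition \ref{inj} it is zero. In particular the terms of finite rank tend to zero.

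By the weighted Schauder estimate, $\hat r|(\beta,f)|$ is then bounded below along a sequence of points at which $\hat r\to0$. Rescale by $\hat r$ at these points. By \eqref{ann} we have $C_1=O(1)$ and $C_0=O(\hat r^{-1})$ in \eqref{L}, so these terms disappear in the limit. We obtain a non-zero solution of $\Box(\beta,f)=0$ which is $O(r^{-1})$, either on Calabi's space or on $(\C^3\setminus0)/\Z_3$. In the second case its lift extends harmonically over the origin of $\C^3$. In both cases the metric is Ricci-flat, so $|(\beta,f)|^2$ is subharmonic and tends to zero at infinity. This contradicts the maximum principle.
\end{proof}

The first two components of $\cF(0)$ are supported in the annuli, where they are $O(1)$ by \eqref{ann}. The third is $O(r_\ve^6)$. Hence
$$\|\cF(0)\|\le Cr_\ve^3=C\ve^{18/7}.$$
If $\ve^{-2}\|\xi\|$ is small, then $\omega(\xi)-\omega_\ve$ has norm at most $C\|\xi\|$ in $C^{1,1/2}_{-2}$, and so at most $C\ve^{-2}\|\xi\|$ in $C^{1,1/2}_0$. The same holds for $df_j$. As $\Psi_\omega$ is a smooth pointwise function of $\omega$, it follows that
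$$\|D\cF(\xi)-\cL\|\le C\ve^{-2}\|\xi\| .$$
Since $18/7>2$, the contraction principle gives a zero $\xi_t$ of $\cF$ with $\|\xi_t\|\le C\ve^{18/7}$. It is unique in this ball, depends continuously on $t$, and is smooth by elliptic regularity. We have proved

\begin{thrm}\label{res}
For small $\ve$ there is a continuous family of smooth solutions $\omega_t=\omega(\xi_t)$, $\gamma_j(\xi_t)$, $t\in\mathcal T$, of the reduced system \eqref{red} on $X$, with $D\cF(\xi_t)$ invertible. Uniformly in $t$,
\begin{equation}\label{vol}
\|\omega_t-\omega_\ve\|_{C^{1,1/2}_0}=O(\ve^{4/7}),\qquad v_p(t):=\ve^{-4}\int_{E_p}\Psi_{\omega_t}=t_p+O(\ve^{4/7}).
\end{equation}
\end{thrm}

\section{Instantons on the tangent and gauge bundles}\label{inst}

\subsection{The tangent bundle as a sum of line bundles}
By \eqref{fix} the fibre over $p\in B$ is $\pi^*p=3D_p+E_p$, where $D_p$ is the strict transform of $\T^4/\Z_3$. By \eqref{b} we can divide $B$ into four sets $B_0,\dots,B_3$ of equal size. For $0\le r\le3$ put
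$$L_r=\OO\Big(\sum_pk_p^rD_p\Big),\qquad k^r_p=\begin{cases}-3,&p\in B_r,\\ \ \ 1,&p\notin B_r.\end{cases}$$
Since $\sum_rk^r_p=0$, the product of the $L_r$ is trivial. Since $\sum_pk_p^r=0$,
\begin{equation}\label{cube}
L_r^{\otimes3}\cong\OO\Big(-\sum_pk^r_pE_p\Big).
\end{equation}
In particular $L_r$ restricts to $\OO(k^r_p)$ on each plane over $p$.

\begin{lemma}\label{split}
As smooth complex bundles, $\bigoplus_rL_r\cong T^{1,0}X\oplus\C$. Moreover there are arbitrarily small $\delta>0$ such that the forms $\delta^{-1}\gamma_{j,\ve}$ are Chern forms of Hermitian holomorphic line bundles $\cM_j$ and, as real bundles,
\begin{equation}\label{TX}
TX\cong\bigoplus_{j=1}^3L_0\otimes L_j\otimes\cM_j .
\end{equation}
\end{lemma}

\begin{proof}
Complex bundles of rank four on a closed oriented six-manifold are determined by their integral Chern classes \cite{Pet}. Let $L=\bigoplus L_r$. Then $c_1(L)=0$. Each plane has triple self-intersection $9$, so by \eqref{cube}
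$$c_3(L)=\tfrac13\sum_rc_1(L_r)^3=-\sum_{r,p}(k^r_p)^3=24b=\chi(X).$$

Let $X^\circ$ be the complement of the planes. On $X^\circ$ we have $[D_p][D_{p'}]=0$ for $p\ne p'$. We also have $3[D_p]^2=0$, since $3[D_p]$ is the class of a general fibre. So $c_2(L)=-6\sum[D_p]^2=0$ on $X^\circ$. By \eqref{fix} the vertical tangent bundle on $X^\circ$ is $\cN\oplus\cN$ with $\cN=\pi^*\OO(-1)\otimes\OO(\sum D_p)$, and the quotient of $T^{1,0}X^\circ$ by it is $\cN^{-2}$. So $c_2(X)=-3\sum[D_p]^2=0$ on $X^\circ$ as well.

By the Gysin sequence, $c_2(X)-c_2(L)$ is an integral combination of classes of lines, one in each plane. Such a line has intersection $-3$ with its own plane and $0$ with the others. Both $c_2(X)$ and $c_2(L)$ take the value $-6$ on each plane. So all coefficients vanish, which proves the first claim.

The class $[\gamma_{j,\ve}]$ is the pull-back of $[\gamma_j]$ from $Z$. By Theorem \ref{orb} there is $c>0$ such that the classes $\ell_j=c[\gamma_{j,\ve}]$ are integral. In real cohomology:
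\begin{itemize}
\item $\ell_j\,c_1(L_r)=0$, by \eqref{cube} and because $\gamma_{j,\ve}$ vanishes near the planes;
\item $\sum\ell_j^2=0$, by \eqref{red};
\item any product of three $\ell_j$ is zero, because each $\gamma_j$ has degree one along $\Sigma$.
\end{itemize}
Put $x_0=\ell_1+\ell_2+\ell_3$ and $x_j=2\ell_j-x_0$. Then $\sum x_r=0$ and $\sum x_r^2=4\sum\ell_j^2$. Twist each $L_r$ by the smooth line bundle with class $Nx_r$, where $N$ is a positive integer. This changes neither $c_1(L)$ nor $c_3(L)$, and it changes $c_2(L)$ by
$$-N\sum_rc_1(L_r)x_r+N^2\sum_{r<r'}x_rx_{r'} .$$
Both sums are torsion classes. So for sufficiently divisible $N$ the twisted bundle is again isomorphic to $T^{1,0}X\oplus\C$. It is so as an SU(4)-bundle, because $X$ is simply connected.

Under $\mathrm{SU}(4)\to\mathrm{SO}(6)$ the bundle $T^{1,0}X\oplus\C$ gives $TX$. The twisted bundle gives the sum of the three line bundles with classes $c_1(L_0\otimes L_j)+2N\ell_j$. Take $\delta^{-1}=2Nc$, and recall that a closed real $(1,1)$-form with integral class is the Chern form of a Hermitian holomorphic line bundle.
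\end{proof}

\subsection{A stable gauge bundle}
Each $B_r$ has at least three points. Choose distinct points $p_1,p_2,p_3\in B_0$ and distinct points $p'_j,p''_j\in B_j$ for $j=1,2,3$. Interchanging $p_j$ with $p_j'$ for each $j$ gives a second division $B'_0,\dots,B'_3$ of $B$, with line bundles $L'_r$.

We have $L'_j\otimes(L_0')^{-1}=\OO\big(4\sum_{B_0'}D_p-4\sum_{B_j'}D_p\big)$. Its sections over $\pi^{-1}(U)$ are pulled back from $U$. Since $\pi^*p=3D_p+E_p$, they are the holomorphic functions on $U$ which vanish twice at the points of $B'_j$. So the direct image is $\OO_{\PP^1}(-b/2)$. Its first cohomology is non-zero, and it injects into $\mathrm{Ext}^1(L_0',L'_j)$ by the Leray spectral sequence. Choose an extension
\begin{equation}\label{V}
0\to L'_1\oplus L'_2\oplus L'_3\to V\to L'_0\to0
\end{equation}
whose three components are all non-zero. Then $\det V$ is trivial. By Lemma \ref{split}, applied to the second division, $V$ has the Chern classes stated in Theorem \ref{main}.

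\begin{lemma}\label{stab}
Compute degrees with a closed positive form $\Psi_\omega$, and suppose that every non-zero effective divisor has degree at least $\mu_0$. If $\deg L'_j<0$ for $j=1,2,3$ and $\deg L'_0<\mu_0$, then $V$ is stable.
\end{lemma}

\begin{proof}
Suppose $\mathcal S\subset V$ is saturated, of rank $1$, $2$ or $3$, and has degree at least zero. Let $\mathcal S'$ be its intersection with $L_1'\oplus L_2'\oplus L_3'$, of rank $k$, and let $\mathcal S''$ be its image in $L'_0$. There is a non-zero map from $\det\mathcal S'$ to the sum of the bundles $L'_I=\bigotimes_{j\in I}L'_j$ with $I\subset\{1,2,3\}$ and $|I|=k$. So $\deg\mathcal S'<0$ unless $k=0$. Hence $\mathcal S''\ne0$ and $k\le2$.

If $\det\mathcal S''\to L'_0$, or a non-zero component $\det\mathcal S'\to L'_I$, vanished along a divisor, we would get $\deg\mathcal S\le\deg L_0'-\mu_0<0$. So all these maps are isomorphisms. The bundles $L'_I$ with $|I|=k$ are distinguished by their restrictions to the planes. Hence only one component $I$ is non-zero, and $\mathcal S'=\bigoplus_{j\in I}L'_j$.

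Now $\mathcal S/\mathcal S'$ splits $V/\mathcal S'\to L'_0$ outside codimension two, and so everywhere by Hartogs' theorem. The components of \eqref{V} with $j\notin I$ then vanish. This is a contradiction, since $|I|\le2$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{proof}

The statements about $X$ and the Chern classes of $V$ have been proved. It remains to solve the equations.

\emph{Step 1: the choice of volumes.} Fix $\ve$ small enough for Theorem \ref{res} and for Step 4 below, and such that $|v_p(t)-t_p|<\frac14$. By Lelong's inequality and the compactness of $\mathcal T$, there is a bound $\mu_0>0$ as in Lemma \ref{stab} which is valid for all $\omega_t$. By \eqref{cube},
\begin{equation}\label{deg}
\deg L_r=\frac{\ve^4}3\Big(4\sum_{p\in B_r}v_p-\sum_{p\in B}v_p\Big),
\end{equation}
and likewise for $L'_r$.

Take $0<\mu<\min(\frac18,\frac14\mu_0\ve^{-4})$. Define $v^*\in\R^B$ to be $1+\mu$ at the points $p_j'$, $1-\mu$ at the points $p''_j$, and $1$ elsewhere. At $v=v^*$,
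$$\deg L_r=0\quad(0\le r\le3),\qquad \deg L'_j=-\tfrac43\mu\ve^4\quad(1\le j\le 3),\qquad \deg L_0'=4\mu\ve^4<\mu_0 .$$
Let $\mathcal U\subset\mathcal T$ be the preimage under $t\mapsto v(t)$ of a small open ball about $v^*$. By Lemma \ref{stab}, $V$ is stable for all $t\in\overline{\mathcal U}$. On $\partial\mathcal T$, the linear homotopy from $v$ to the identity avoids $v^*$. So $v$ has Brouwer degree one over $v^*$ on $\mathcal T$, and by excision on $\mathcal U$.

\emph{Step 2: the anomaly cancellation.} By \eqref{cube}, $L_0\otimes L_j$ has a Chern form $\theta_j^0$ supported where $r<r_\ve$. Thus $\theta_j^0\wedge\gamma_{j,\ve}=0$. For functions $\psi_j$ of mean zero put $\theta_j=\theta^0_j+dd^c\psi_j$. Then
$$2\sum_j\theta_j\wedge\gamma_j(\xi)=dd^c\Xi_1,\qquad \Xi_1=2\sum_j(\psi_j\gamma_{j,\ve}+f_j\theta_j).$$

The divisors $E_p$ are disjoint, and $\sum_r(k^r_p)^2=12$ for both divisions of $B$. So in real Bott--Chern cohomology
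$$\sum_jc_1(L_0\otimes L_j)^2=\sum_rc_1(L_r)^2=\tfrac43\sum_p[E_p]^2=\sum_rc_1(L'_r)^2=2\,ch_2(V).$$
Fix a smooth metric $h_0$ on $V$ with determinant one, and a smooth real $(1,1)$-form $\Xi_0$ with $dd^c\Xi_0=\sum(\theta^0_j)^2-2ch_2(V,h_0)$. For a metric $h$ with determinant one, let $\widetilde{ch}_2(h)$ be the Bott--Chern secondary form along the straight path from $h_0$ to $h$. It depends on two derivatives of $h$, and $dd^c\widetilde{ch}_2(h)=ch_2(V,h)-ch_2(V,h_0)$. Then
$$\sum_j\theta_j^2-2\,ch_2(V,h)=dd^c\Xi_2,\qquad \Xi_2=\Xi_0+\sum_j\psi_j(\theta_j+\theta_j^0)-2\,\widetilde{ch}_2(h).$$
By \eqref{keep}, the anomaly cancellation \eqref{ac6} therefore holds for
\begin{equation}\label{final}
\omega=\omega(\xi)-\delta\,\Xi_1-\delta^2\,\Xi_2,\qquad \Theta_j=\theta_j+\delta^{-1}\gamma_j(\xi),\qquad 2\pi^2\alpha'=\delta^2 .
\end{equation}

\emph{Step 3: the remaining equations.} Consider the first equation of \eqref{final} together with
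\begin{equation}\label{sys}
\cF(\xi,\omega)=0,\qquad \Lambda_\omega\theta_j=c_j,\qquad \Lambda_\omega F_h=0 .
\end{equation}
The unknowns are $\omega\in C^{1,1/2}$, $\xi\in C^{2,1/2}\oplus W$, $\psi_j,h\in C^{3,1/2}$, and constants $c_j$. The parameters are $t\in\overline{\mathcal U}$ and $\delta$. The forms $\Xi_1,\Xi_2\in C^{1,1/2}$ depend smoothly on the unknowns.

For $\delta=0$ there is a solution with $\xi=\xi_t$ and $\omega=\omega_t$. Indeed, the map $(\psi,c)\mapsto\Lambda_\omega dd^c\psi-c$, with $\psi$ of mean zero, has index zero and is injective by the maximum principle. This determines $\psi_j$ and $c_j$. By the Li--Yau theorem \cite{LY1}, the stable bundle $V$ has a unique Hermitian--Yang--Mills metric with determinant one.

At this solution the linearized system is triangular. The block for $(\omega,\xi)$ is invertible by Theorem \ref{res}, and the block for $(\psi_j,c_j)$ by the previous paragraph. The block for $h$ is $i\Lambda_\omega\bar\partial\partial_h$ on trace-free Hermitian endomorphisms. It has index zero and its kernel consists of parallel endomorphisms, so it is invertible because $V$ is simple (see \cite{LT}).

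As in \cite{AGF,CPY} we now apply the implicit function theorem. Since $\overline{\mathcal U}$ is compact, it gives solutions for all $t\in\overline{\mathcal U}$ and all small $\delta$, depending continuously on $(t,\delta)$. After $\omega$ is eliminated, the system is elliptic in the sense of Douglis and Nirenberg, with $(\beta,f)$ of weight two and $(\psi_j,h)$ of weight three. This is because at $\delta=0$ its symbol is triangular with Laplacians on the diagonal. So the solutions are smooth \cite{DN}.

By Lemma \ref{gauge} they satisfy $d\Psi_\omega=0$ and $\gamma_j(\xi)\wedge\omega^2=0$. The volumes $\ve^{-4}\int_{E_p}\Psi_\omega$ tend to $v_p(t)$ uniformly as $\delta\to0$. By Step 1, for each small $\delta$ they equal $v^*$ at some $t\in\mathcal U$. For this $t$, \eqref{deg} gives $\deg(L_0\otimes L_j)=0$. Hence $c_j=0$ and $\Theta_j\wedge\omega^2=0$.

Take $\delta$ as in Lemma \ref{split}. Then the $\Theta_j$ are Chern forms of the three line bundles in \eqref{TX}, and conditions a)--d) of Section 2 hold. This proves part a) of the theorem.

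\emph{Step 4: the holonomy groups.} The flux is non-zero because $X$ is not K\"ahler. The holonomy group of $\nabla^+$ lies in SU(3), and it is connected because $X$ is simply connected. In Calabi's space choose finitely many loops whose parallel transports leave no non-zero proper subspace of $\mathfrak{su}(3)$ invariant. This condition is open, and $\nabla^+$ depends only on the one-jet of the metric. By \eqref{vol} the condition holds for the corresponding loops in $X$, provided $\ve$ and then $\delta$ are small. So the holonomy algebra is a non-zero invariant subspace, and it equals $\mathfrak{su}(3)$. This proves b).

The bundle $V$ is simple and carries a Hermitian--Yang--Mills metric. So it is stable for the final metric, and $A$ is irreducible. A proper connected irreducible subgroup of SU(4) preserves a non-degenerate bilinear form on $\C^4$. Such a holonomy group would give $V\cong V^*$ and $c_3(V)=0$. This proves c) and completes the proof of Theorem \ref{main}. \qed

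\end{document}
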